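\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bn}{\mathbf n}
\newcommand{\ve}{\varepsilon}
\newcommand{\he}{\hat\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2.}}

\begin{document}
\title[Stable finite energy blow-up for IPM]{Stable singularity formation for finite energy solutions of the incompressible porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the unforced inviscid incompressible porous medium equation (IPM) on the whole plane. For every sufficiently small $\alpha>0$ we exhibit a ball of $C^{1,\alpha}(\R^2)$ in which all initial densities of finite energy blow up in finite time. No symmetry is imposed, and the perturbations may be as rough as the centre of the ball. The singularity forms at one point, at the scale-invariant rate $(T-t)^{-1}$, and the H\"older exponent of the final density does not depend on the datum. As a consequence, stable blow-up data are dense for the $H^1$ norm and for the H\"older norms of order less than $1-\alpha$. The proof rests on a cascade of nearly parallel waves, each of which releases the next one without any tuning of the datum. We reduce this cascade to a planar return map, find a periodic orbit along which the differential of the map vanishes, and show that (IPM) follows this orbit.
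\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{The incompressible porous medium equation}

A fluid of variable density $\rho$, moving under gravity through a homogeneous porous medium, obeys
\begin{equation}\label{IPM}
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \operatorname{div}u=0,\qquad u+\nabla P=-(0,\rho).
\end{equation}
We work on $\R^2$. Eliminating the pressure gives $u=v(D)\rho$ with
\[
v(k)=\frac{k_2\,k}{|k|^2}-(0,1),\qquad v(k)\cdot k=0 .
\]
We speak of \emph{finite energy} when $\rho_0\in L^2$, so that $\|u(t)\|_{L^2}\le\|\rho(t)\|_{L^2}=\|\rho_0\|_{L^2}$.

The local theory is classical; see \cite{CGO}, and \cite[Chapters 3 and 7]{BCD} for the transport estimates in H\"older spaces. If $0<\alpha<1$ and $\rho_0\in C^{1,\alpha}\cap L^2$, there is a unique maximal solution on an interval $[0,T)$. The pair $(\rho,u)$ is locally bounded in time with values in $C^{1,\alpha}\cap L^2$, and continuous with values in $C^1$. If $T<\infty$, then $\int_0^T(\|\nabla\rho\|_{L^\infty}+\|\nabla u\|_{L^\infty})\,dt=\infty$, and we say that the solution \emph{blows up}.

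The question addressed here is whether blow-up with finite energy can survive all small perturbations of the initial density.

\subsection{Connection with earlier blow-up constructions}

Explicit singular solutions of infinite energy go back to \cite{CGO,CCGO}. For densities linear in the vertical variable, \eqref{IPM} becomes a one-dimensional equation. Collot, Prange and Tan \cite{CPT} proved that the self-similar solution of \cite{CCGO} is stable within this reduced equation under $C^3$ perturbations, and that it is not stable below $C^2$. Their work is our starting point.

For finite energy, Kiselev and Yao \cite{KY} obtained unbounded growth of derivatives, and Dembski \cite{De} obtained blow-up from symmetric Lipschitz data in a wedge. Self-similar profiles in the presence of a boundary were computed numerically in \cite{W}. C\'ordoba and Mart\'inez-Zoroa \cite{CM} discovered that a sequence of oscillating layers, each amplified by the previous one, produces a singularity when a spatially smooth source is allowed. Alp\"oge, Buckmaster and Coiculescu \cite{ABC} made the source smooth in time as well. Very recently, Zheng \cite{Z} and Dai \cite{Dai} removed the source and constructed smooth periodic data that blow up.

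In \cite{Z,Dai} the density is odd, and each layer is selected through conditions imposed at a later time. These constructions produce particular solutions and do not describe what happens to nearby data. To our knowledge, no stable singularity of finite energy was known for \eqref{IPM} on the plane or on the torus.

The use of a small H\"older exponent in blow-up problems is due to Elgindi \cite{E}, for the Euler equations. His solution is stable within a symmetry class, in weighted norms \cite{EGM}. We refer to \cite{CH,EP} for the Boussinesq system, and to \cite{CMZ} for a cascade of vortex layers with $C^{1,\alpha}$ velocity.

\subsection{Stable blow-up for finite energy solutions of (IPM)}

Our main result is that the set of blow-up data has nonempty interior in a space where the equation is well posed.

\begin{thm}\label{Th-main}
There is $\alpha_0>0$ such that the following holds for every $\alpha\in(0,\alpha_0]$. There exist a compactly supported $\rho_*\in C^{1,\alpha}(\R^2)$, smooth away from the origin, and constants $\delta,C>0$ and $\beta\in(0,\alpha)$, such that every $\rho_0\in C^{1,\alpha}\cap L^2$ with
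\begin{equation}\label{ball}
\|\rho_0-\rho_*\|_{C^{1,\alpha}(\R^2)}\le\delta
\end{equation}
generates a solution of \eqref{IPM} that blows up at a finite time $T$. Let $x(t)$ be the trajectory of the particle starting from the origin.
\begin{enumerate}
\item[(i)] For all $t<T$ and $x\in\R^2$,
\begin{gather*}
|\nabla\rho(t,x(t))|\ge\frac1{C(T-t)},\\
|\nabla\rho(t,x)|+|\nabla u(t,x)|\le\frac{C}{T-t+\min(1,|x-x(t)|^\beta)} .
\end{gather*}
\item[(ii)] As $t\to T$, the point $x(t)$ tends to a limit $x_T$, and $\rho(t)$ converges uniformly to a function $\rho_T\in C^{1-\beta}(\R^2)$. This function is $C^1$ outside $x_T$. It is not of class $C^\sigma$ near $x_T$ for any $\sigma>1-\beta$.
\end{enumerate}
\end{thm}

Because the perturbation is arbitrary, a small copy of $\rho_*$ can be inserted into any density.

\begin{thm}\label{Th-dense}
Let $\alpha\in(0,\alpha_0]$, and let $\mathcal S$ be the interior, in $C^{1,\alpha}\cap L^2$, of the set of data that blow up. For every $\bar\rho\in C^{1,\alpha}\cap L^2$ and every open ball of $\R^2$, there are data $\rho_0^{(n)}\in\mathcal S$ equal to $\bar\rho$ outside this ball, with lifespans tending to $0$, such that $\rho_0^{(n)}-\bar\rho\to0$ in $H^1$ and in $C^\sigma$ for all $\sigma<1-\alpha$.
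\end{thm}

\begin{rmk}\ \\
\emph{- The perturbations.} The norm in \eqref{ball} carries no weight, and there is no symmetry or orthogonality condition. The perturbation contains waves of all directions, positions and scales, and they are amplified by the instability that drives the blow-up. We prove that, up to a constant independent of the scale, none is amplified more than the waves of $\rho_*$.

\smallskip\noindent
\emph{- Self-similarity.} The solutions are nearly discretely self-similar. There are $K,\Lambda>1$ and times $t_j$, with $T-t_j$ comparable to $K^{-j}$, at which the density seen from $x(t_j)$ at scale $\Lambda^{-j}$ is close to an affine function plus a sine wave. The slope of this wave is comparable to $K^j$, and its direction is close to a $10$-periodic sequence. See Proposition \ref{Prop-cascade} and Lemma \ref{Le-wave}. We do not prove convergence to an exactly self-similar solution.

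\smallskip\noindent
\emph{- Regularity.} The exponent $\alpha_0$ is very small and we do not estimate it. Our data are therefore much rougher than those of \cite{Z,Dai}. Whether an open set of smooth data blows up is not decided here.
\end{rmk}

\subsection{Organization of the article and sketch of proof}

The datum $\rho_*$ is a lacunary sum of wave packets with almost the same direction. As in \cite{CM,Z,Dai}, the shear of a dominant wave turns and amplifies the finer ones. The difference is that here all the finer waves travel together, and the first of them releases the others when it has accumulated enough shear. The time and direction of this release are chosen by the solution itself.

In Section \ref{S2} we describe one release by a map of the plane. We construct a cycle of ten such maps that has a vanishing differential and a very large amplification. In Section \ref{S3} we prove that the infinite system of waves follows this cycle, even when it is perturbed at every step.

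In Section \ref{S4} we estimate the linearized equation along the cascade, for waves of arbitrary direction. Section \ref{S5} introduces the datum and a bootstrap assumption on the Littlewood--Paley blocks of the solution. It is closed in Section \ref{S6} by testing the equation, along each particle, against solutions of the adjoint linearized equation. This kind of duality is inspired by \cite{KN}. Between the scales of two packets the error is quadratically small, and at the scale of a packet an Osgood argument shows that the solution is locally a plane wave. The theorems are deduced in Section \ref{S7}.

The parameters are fixed in the following order: the amplification $L$, the tolerance $\eta$, the bootstrap constant $A$, and the scale ratio $\Lambda$, which determines $\alpha$.

\section{Plane waves and their return map}\label{S2}

\subsection{Waves on an affine background}

A \emph{background} is a locally bounded measurable function $t\mapsto B=(\xi,M)$, where $\xi\in\R^2$ and $M$ is a trace-free matrix. We think of $Bz=(\xi\cdot z,Mz)$ as the linear part of $(\rho,u)$ near a particle. The linearized equation
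\begin{equation}\label{lin}
\partial_t\theta+Mz\cdot\nabla\theta+\xi\cdot v(D)\theta=0
\end{equation}
has the solutions $a(t)\sin(k(t)\cdot z+\mathrm{const})$, where
\begin{equation}\label{wave}
\dot k=-M^Tk,\qquad \dot a=-\xi\cdot v(k)\,a .
\end{equation}
We call $(k,a)$ a \emph{wave on $B$}. Such systems are classical in hydrodynamic stability \cite{CC,FV,LH}.

Put $\bn(\phi)=(\sin\phi,\cos\phi)$ and $\bn'(\phi)=(\cos\phi,-\sin\phi)$, and write $k=|k|\bn(\phi)$ and $g=a|k|$. Then $v(k)=\sin\phi\,\bn'$. At a point where its phase vanishes, the wave adds to the background the pair
\begin{equation}\label{W}
W=\big(g\,\bn,\ g\sin\phi\ \bn'\otimes\bn\big).
\end{equation}
By \eqref{wave}, $\dot\phi$ and $\dot g/g$ are linear in $B$ and smooth in $\phi$. A second wave, with angle $\tilde\phi$ and slope $\tilde g$, placed on the background $W$, satisfies
\begin{equation}\label{pair}
\dot{\tilde\phi}=g\sin\phi\,\sin^2(\tilde\phi-\phi),\qquad
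\dot{\tilde g}/\tilde g=g\cos\phi\,\sin^2(\tilde\phi-\phi).
\end{equation}
So, if $(g,\phi)$ is frozen, a turn by an angle $\chi$ multiplies $\tilde g$ by $e^{\chi\cot\phi}$. This is the angular amplification of \cite{CM}, in the form used in \cite{Z,Dai}.

\subsection{A superstable cycle}

The shear accumulated by the turning wave will be proportional to
\[
F(\phi,\chi)=e^{\chi\cot\phi}\sin\chi,\qquad \partial_\chi F=e^{\chi\cot\phi}\,\frac{\sin(\phi+\chi)}{\sin\phi}.
\]
Let $\bar\phi\ne\bar\phi'$ belong to $(0,\pi/2)$ and let $\bar\chi=\bar\phi'-\bar\phi$. The \emph{step} from $\bar\phi$ to $\bar\phi'$ is the map $(p,\phi)\mapsto(p',\phi')$ defined near $(0,\bar\phi)$ by
\begin{equation}\label{stepmap}
e^pF(\phi,\chi)=F(\bar\phi,\bar\chi),\qquad e^{p+p'}\sin^2\chi=\sin^2\bar\chi,\qquad \phi'=\phi+\chi .
\end{equation}
It sends $(0,\bar\phi)$ to $(0,\bar\phi')$. Its differential at that point is determined by
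\begin{equation}\label{dstep}
dp+(\cot\bar\phi+\cot\bar\chi)\,d\chi=\frac{\bar\chi}{\sin^2\bar\phi}\,d\phi,\qquad dp'=-dp-2\cot\bar\chi\,d\chi ,
\end{equation}
and has determinant $(\cot\bar\chi-\cot\bar\phi-\bar\chi/\sin^2\bar\phi)/(\cot\bar\phi+\cot\bar\chi)$.

Let $U_\psi$ be the differential of the excursion $\pi/4\to\psi\to\pi/4$. Four well-chosen excursions erase all perturbations to first order.

\begin{prop}\label{Prop-dead}
There are $\psi_1\in(\pi/4,\pi/2)$ and $\psi_2\in(0,\pi/4)$ such that
\[
U_{\psi_1}U_{\psi_2}^2U_{\psi_1}=0.
\]
\end{prop}

\begin{proof}
\step{1}{Computation of $U_\psi$} Set
\[
\chi=\psi-\tfrac\pi4,\quad c=\cot\chi,\quad \gamma=\cot\psi,\quad
H=1-\gamma+\chi(1+\gamma^2),\quad Z=2\chi-\frac{2\chi(1+\gamma)}{H}.
\]
The number $H$ has the sign of $\chi$, and $|H|\ge2|\chi|$. Let $d\chi_0,d\chi_1$ be the variations of the two turning angles, and let $\sigma=d\chi_0+d\chi_1$. By \eqref{dstep}, the excursion adds $(2c\sigma,\sigma)$ to $(dp,d\phi)$, and
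\[
(1+c)\,d\chi_0=2\chi\,d\phi-dp,\qquad (c-\gamma)\,\sigma=H\,d\chi_0+\chi(\gamma^2-1)\,d\phi .
\]
The addition formula for the cotangent gives $(1+c)(1-\gamma)=2$ and $(1+c)(c-\gamma)=\sin^{-2}\chi$. Therefore
\[
U_\psi=I+\mathsf x\otimes\mathsf y,\qquad \mathsf x=(2c,1),\qquad \mathsf y=H\sin^2\chi\,(-1,Z),
\]
and $\det U_\psi=1+H\sin^2\chi\,(Z-2c)$.

\step{2}{Choice of $\psi_1$} The equation $\cot\chi=1+2\chi$ has a root $\chi_1\in(\pi/8,\pi/4)$. For $\psi_1=\pi/4+\chi_1$ the first step has determinant zero, so $\det U_{\psi_1}=0$. Since $H_1>0$, this gives $2c_1-Z_1>0$. It also shows that $U_{\psi_1}$ is the projection with kernel $\R\mathsf x_1$ and range $\mathsf y_1^\perp$:
\[
U_{\psi_1}=\mathsf r\otimes\mathsf l,\qquad \mathsf r=(Z_1,1),\qquad \mathsf l=\frac{(-1,2c_1)}{2c_1-Z_1}.
\]
From $H_1\ge2\chi_1$ and $\gamma_1<1$ we get $Z_1\ge2\chi_1-2>-\pi/2$.

\step{3}{Choice of $\psi_2$} We have $U_{\psi_1}U_\psi^2U_{\psi_1}=\mathsf f(\psi)\,U_{\psi_1}$, with the continuous function
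\[
\mathsf f(\psi)=1+(1+\det U_\psi)\,(\mathsf l\cdot\mathsf x)\,(\mathsf y\cdot\mathsf r),\qquad 0<\psi<\pi/4 .
\]
As $\psi\uparrow\pi/4$, we have $H=O(\chi)$ and $Z=O(1)$, so $\mathsf f\to1$. As $\psi\downarrow0$, we have $H\to-\infty$, $Z\to-\pi/2$ and $c\to-1$. Hence $\det U_\psi\to-\infty$, the factor $\mathsf l\cdot\mathsf x$ has a positive limit, and $\mathsf y\cdot\mathsf r=H\sin^2\chi\,(Z-Z_1)\to+\infty$. Thus $\mathsf f\to-\infty$, and $\mathsf f$ has a zero $\psi_2$.
\end{proof}

We complete these four excursions by a fifth one that amplifies strongly. For large $L$, let $(\bar\phi_i)_{i\ge0}$ be the $10$-periodic sequence starting with
\[
\tfrac1L,\ \tfrac\pi4,\ \psi_1,\ \tfrac\pi4,\ \psi_2,\ \tfrac\pi4,\ \psi_2,\ \tfrac\pi4,\ \psi_1,\ \tfrac\pi4 .
\]
Let $\bar\chi_i=\bar\phi_{i+1}-\bar\phi_i$, and let $R_i$ be the step from $\bar\phi_i$ to $\bar\phi_{i+1}$. We have $|\cot\bar\phi_i+\cot\bar\chi_i|\ge1/(CL)$. So $R_i$ is defined on a ball of radius $L^{-C}$, where its first two derivatives are at most $L^C$. Here $C$ is an absolute constant. By Proposition \ref{Prop-dead},
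\begin{equation}\label{dead}
D(R_9\circ\dots\circ R_0)(0,\bar\phi_0)=0 .
\end{equation}
Finally we set
\begin{equation}\label{param}
K=e^{\sqrt L},\qquad \lambda_i=K\,\frac{\sin\bar\chi_i}{\sin\bar\chi_{i+1}}\,e^{-\bar\chi_i\cot\bar\phi_i},\qquad
\ve=|\lambda_0\cdots\lambda_9|^{1/10},\qquad \he=\ve^{3/4}.
\end{equation}
Then $|\lambda_i|\le CK$ and $|\lambda_0|\le e^{-L/2}$. As $L\to\infty$, every fixed power of $L$ is smaller than $K^{1/100}$, and $\ve$ is smaller than every fixed power of $1/K$. We use both facts freely, for finitely many absolute exponents.

\section{Stability of the cascade of waves}\label{S3}

\subsection{The perturbed cascade}

Consider backgrounds $B_i=(\xi_i,M_i)$ for $i\ge-1$. For $i\ge0$, let $(k_i,a_i)$ be a wave on $B_{i-1}$, with angle $\phi_i$, slope $g_i$, and pair $W_i$ as in \eqref{W}. Write $\chi_i=\phi_{i+1}-\phi_i$ and
\[
k_{i+1}=s_ik_i+c_i|k_i|^{-1}\bn'(\phi_i),
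\]
so that $c_i=|k_i||k_{i+1}|\sin\chi_i$ and $\tan\chi_i=c_i/(s_i|k_i|^2)$. The initial values are
\begin{equation}\label{init}
\begin{gathered}
k_0=\bn(\bar\phi_0),\qquad s_0=K^{-1/4},\qquad s_i=1\quad(i\ge1),\\
c_i=\bar c_i:=K^{-2i-1}\sin\bar\chi_i,\qquad g_0=1,\qquad g_{i+1}=\lambda_ig_i .
\end{gathered}
\end{equation}
In particular $g_i$ has the sign of $\bar\chi_i$, and $k_i(0)$ converges to a nonzero vector $q(0)$ that depends only on $L$.

We define the release times by $t_0=0$ and
\[
t_i=\inf\{t\ge t_{i-1}:\ s_i(t)\le K^{-1/4}\}.
\]
Let $I_j=[t_j,t_{j+1})$, let $j(t)=\sup\{j:t_j\le t\}$, and let $G_j=|g_j(t_j)|$. We say that we have a \emph{cascade with error $\eta$} if
\begin{equation}\label{casc}
|B_{-1}|\le\eta,\qquad |B_i-B_{i-1}-W_i|\le\eta\,b_i\quad(i\ge0),
\end{equation}
where $b_i(t)=G_m\he^{\,i-m}$ with $m=\min(i,j(t))$.

A cascade given on $[0,T')$ extends to all times if we set the errors to zero afterwards, because the equations form a triangular system of linear ODEs.

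\begin{prop}\label{Prop-cascade}
For $L$ large there is $\eta>0$ such that, in every cascade with error $\eta$, the times $t_j$ are finite and increasing. For $t\in I_j$, $i\ge0$ and $m=\min(i,j)$,
\begin{equation}\label{sizes}
|I_j|\approx G_j^{-1},\qquad |k_i(t)|\approx K^{-m},\qquad |g_i(t)|\approx G_m\ve^{\,i-m},
\end{equation}
with constants depending only on $L$. Moreover, for an absolute constant $C$,
\begin{equation}\label{sizes2}
\begin{gathered}
K/C\le G_{j+1}/G_j\le CK,\qquad |\phi_j(t_j)-\bar\phi_j|\le K^{-1/8},\\
\sum_{i\ne j}|g_i(t_j)|\le CG_j/K\quad\text{if $10$ divides $j$}.
\end{gathered}
\end{equation}
\end{prop}

\subsection{Proof of Proposition \ref{Prop-cascade}}

In this proof the constants in $C$, $O(\cdot)$ and $\approx$ are absolute, and $\kappa=K^{-1/5}$. A trace-free matrix preserves the cross product of two solutions of $\dot k=-M^Tk$. Hence \eqref{wave}, \eqref{pair} and \eqref{casc} give
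\begin{align}
\dot c_i&=O(\eta b_i|k_i||k_{i+1}|),\label{E1}\\
\dot s_i&=-c_i|k_i|^{-2}\big(g_i\sin\phi_i+O(|B_{i-1}|)\big)+O(\eta b_i|k_{i+1}|/|k_i|),\label{E2}\\
\dot\chi_i&=g_i\sin\phi_i\sin^2\chi_i+O(|B_{i-1}||\chi_i|+\eta b_i),\label{E3}\\
\tfrac{d}{dt}\log|g_{i+1}/g_i|&=g_i\cos\phi_i\sin^2\chi_i+O(|B_{i-1}||\chi_i|+\eta b_i).\label{E4}
\end{align}
The derivatives of $\phi_i$, $\log|g_i|$ and $\log|k_i|$ are $O(|B_{i-1}|)$. We prove the following statements by induction on $i\ge 0$.

\begin{enumerate}
\item[(a$_i$)] On $I_j$ with $j<i$, we have $|\log(g_{i+1}/(\lambda_ig_i))|\le K^{-(i-j)/8}$ and $c_i/\bar c_i=1+O(K^{-1})$. Also $|s_i-1|\le K^{-(i-j)/8}$ if $j\le i-2$, and $K^{-1/4}\le s_i\le2$ if $j=i-1$.
\item[(b$_i$)] The time $t_i$ is finite, and $G_i\approx KG_{i-1}$ if $i\ge1$. With $p_i=\log(K^{2i}|k_i(t_i)|^2)$, we have $e_i:=|p_i|+|\phi_i(t_i)-\bar\phi_i|\le K^{-1/8}$.
\item[(c$_i$)] There is $\hat t_i\in(t_i,\hat t_{i-1})$, where $\hat t_{-1}=\infty$, with the following properties on $[t_i,\hat t_i]$. The angle $\chi_i$ has the sign of $\bar\chi_i$, and its modulus increases from a value $\approx K^{-3/4}$ to $|\bar\chi_i|+L^{-2}$. The quantities $\phi_i$, $\log|g_i|$, $\log|k_i|$ vary by at most $\kappa$. If $g,\phi,k$ denote the values of $g_i,\phi_i,k_i$ at $t_i$, then, up to factors $1+O(\kappa)$,
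\[
\dot\chi_i=g\sin\phi\sin^2\chi_i,\qquad g_{i+1}=\lambda_i\,g\,e^{\chi_i\cot\phi},\qquad |k_{i+1}|=\frac{\bar c_i}{|k|\sin\chi_i}.
\]
\end{enumerate}

For $i=0$, statement (a$_0$) is empty, (b$_0$) holds by \eqref{init}, and (c$_0$) follows from Step 4 below with $|B_{-1}|\le\eta$. Let $i\ge1$ and assume the statements for smaller indices.

\step{1}{Consequences of the induction hypothesis} Let $J_j=I_j$ for $j\le i-2$, and $J_{i-1}=[t_{i-1},\hat t_{i-1}]$. By (c$_j$), on $J_j$ we have $|g_{j+1}|\le CKG_j$ and $|k_{j+1}|\approx K^{-j-1}/|\sin\chi_j|$. Multiplying the estimates (a$_l$) for $j<l<i$, we obtain on $J_j$
\[
|g_i|+|B_{i-1}|\le(CK)^{i-j}G_j,\qquad K^{-1/4}|k_{j+1}|/C\le|k_i|\le C|k_{j+1}| .
\]
On $J_{i-1}$ we have the better bound $|B_{i-1}|\le CG_{i-1}$. Taking $\chi_j$ as the variable of integration gives
\begin{equation}\label{intk}
\int_{J_j}G_j|k_{j+1}|^{-2}\,dt\le CLK^{2j+2}.
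\end{equation}

As long as $|s_i|\le2$ and $|c_i|\le2|\bar c_i|$, we have $|k_{i+1}|\le C|k_i|$. The terms containing $\eta$ in \eqref{E1}--\eqref{E4} then change $c_i/\bar c_i$, $s_i$, $\chi_i$ and $\log|g_{i+1}/g_i|$ on $J_j$ by at most $C(L)\eta(K^2\he)^{i-j}$. We take $\eta$ so small that this is less than $K^{-2-(i-j)}$. These terms are then negligible in Steps 2 and 3, and $c_i/\bar c_i=1+O(K^{-1})$.

\step{2}{Before $t_{i-1}$} For $j\le i-2$, Step 1 gives
\[
\int_{I_j}|\bar c_i|\,|k_i|^{-2}\big(|g_i|+|B_{i-1}|\big)\,dt\le CLK^{3/2}(C/K)^{i-j}.
\]
This controls the variation of $s_i$ in \eqref{E2}. Since $|\chi_i|\le C|\bar c_i||k_i|^{-2}$ while $s_i\ge1/2$, it also controls \eqref{E4}. Summing over $j$ proves (a$_i$) for $j\le i-2$. At time $t_{i-1}$, both $s_i-1$ and $\log(g_{i+1}/(\lambda_ig_i))$ are $O(LK^{-1/2})$.

\step{3}{The release} Consider $J_{i-1}$, and put $\phi=\phi_{i-1}(t_{i-1})$ and $\chi=\chi_{i-1}(t)$. By \eqref{intk}, the term $B_{i-1}$ contributes $O(L/K)$ to $s_i$. In the main term of \eqref{E2} we insert the formulas of (c$_{i-1}$), together with $\sin\phi_i=(1+O(L\kappa))\sin(\phi+\chi)$. The constants \eqref{param} and \eqref{init} were chosen so that
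\[
c_i\,g_i\sin\phi_i\,|k_i|^{-2}\,dt=(1+O(L\kappa))\,\frac{e^{p_{i-1}}\,\partial_\chi F(\phi,\chi)}{F(\bar\phi_{i-1},\bar\chi_{i-1})}\,d\chi .
\]
Therefore
\[
s_i=1-\frac{e^{p_{i-1}}F(\phi,\chi)}{F(\bar\phi_{i-1},\bar\chi_{i-1})}+O(L\kappa).
\]
The fraction increases with $|\chi|$. It equals $1$ at the angle prescribed by $R_{i-1}$, and its derivative near that angle is at least $1/(CL)$ in modulus. Hence $t_i\in(t_{i-1},\hat t_{i-1})$, and the formula for $|k_i|$ in (c$_{i-1}$) yields
\[
(p_i,\phi_i(t_i))=R_{i-1}\big(p_{i-1},\phi_{i-1}(t_{i-1})\big)+O(L^C\kappa).
\]

By \eqref{dead}, a full period gives $e_{10n+10}\le L^C(e_{10n}^2+\kappa)$. Since $e_0=0$, it follows that $e_{10n}\le K^{-1/7}$ at every multiple of $10$ reached so far. The intermediate errors are at most $L^CK^{-1/7}\le K^{-1/8}$. The formula for $g_i$ now gives $G_i\approx KG_{i-1}$, and (b$_i$) is proved. After $t_i$, the angle $\chi_{i-1}$ still has to move by at least $L^{-2}/2$, so
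\begin{equation}\label{room}
\hat t_{i-1}-t_i\ge1/(CL^2G_{i-1}).
\end{equation}

On $I_{i-1}$ we have $|\chi_i|\le CK^{1/4}|\bar c_i||k_i|^{-2}\le CK^{-3/4}$. Thus $|g_i||\chi_i|+|B_{i-1}|\le CK^{1/4}G_{i-1}$, and by \eqref{intk} the integral of \eqref{E4} over $I_{i-1}$ is $O(LK^{-1/2})$. This completes (a$_i$), and shows that $g_{i+1}=\lambda_ig_i(1+O(LK^{-1/2}))$ at $t_i$.

\step{4}{The turn} At $t_i$, the angle $\chi_i$ has the sign of $g_i$, and $|\chi_i|\approx K^{-3/4}$. Until $\hat t_{i-1}$ we have $|B_{i-1}|\le CG_i/K$. During a time $CLK^{3/4}/G_i$, which is much shorter than \eqref{room}, the quantities $\phi_i$, $\log|g_i|$, $\log|k_i|$ therefore vary by $O(LK^{-1/4})$.

If $\eta$ is small in terms of $L$, the ratio $c_i/\bar c_i$ remains $1+O(K^{-1})$, and the error terms in \eqref{E3} and \eqref{E4} are $O(K^{-1/4}G_i\sin^2\chi_i)$. Thus $|\chi_i|$ increases, and reaches $|\bar\chi_i|+L^{-2}$ within the time just mentioned. Dividing \eqref{E4} by \eqref{E3} and integrating gives the formula for $g_{i+1}$. The formula for $|k_{i+1}|$ is the definition of $c_i$. All relative errors are $O(L^CK^{-1/4})$, hence smaller than $\kappa$. This proves (c$_i$) and closes the induction.

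\step{5}{Conclusion} By (c$_j$), $|I_j|\approx K^{3/4}/(G_j\sin\bar\phi_j)$. The intervals $[t_i,\hat t_i]$ are nested, which gives \eqref{sizes} for $i\le j$. For $i>j$, combine (c$_j$), the summable errors in (a$_l$), and the identity $|\lambda_l\cdots\lambda_{l+9}|=\ve^{10}$.

If $10$ divides $j$, then at time $t_j$ the waves $i<j$ have total slope $O(G_j/K)$. The waves $i>j$ have total slope at most $(CK)^{10}e^{-L/2}G_j$. This gives the last estimate in \eqref{sizes2}. \qed

\section{Linear estimates along the cascade}\label{S4}

From now on $L$ and $\eta$ are fixed, and the constants in $\lesssim$ and $\approx$ may depend on them. We consider a cascade with error $\eta$ on $[0,T']$, with $j(T')<\infty$. By \eqref{casc} and \eqref{sizes}, $B_i$ converges to a background $B=(\xi,M)$. We assume that
\begin{equation}\label{transp}
\dot\xi=-M^T\xi ,
\end{equation}
which will hold because $\xi$ will be the gradient of a transported density.

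\subsection{Two distinguished directions}

The vectors $k_i$ converge to a solution $q$ of $\dot q=-M^Tq$.

\begin{lem}\label{Le-hyp}
For $t\in I_j\cap[0,T']$,
\[
G_j\approx|\xi|\approx K^j,\qquad |M|\lesssim K^j,\qquad |q|\approx K^{-j},\qquad |\xi\times q|\approx1 .
\]
A wave on $B$ with $k=\xi$ has constant amplitude. A wave with $k=q$ satisfies $a(t)/a(0)\approx(K^2/\ve)^j$.
\end{lem}

\begin{proof}
By \eqref{sizes}, $|q|\approx K^{-j}$ and $|B|\lesssim G_j$. The product $\xi\times q$ is constant. At $t=0$, \eqref{sizes2} gives $\xi=\bn(\bar\phi_0)+O(K^{-1}+\eta)$, while \eqref{init} shows that the angle between $\bn(\bar\phi_0)$ and $q$ is of order $K^{-3/4}$. So this constant is $\approx1$, and $G_j\gtrsim|\xi|\gtrsim K^j$.

Decompose $\xi=sq+c|q|^{-2}q^\perp$. Then $c$ is constant and $|\dot s|\lesssim|M||q|^{-2}$, as in \eqref{E2}. Since $\int_{I_j}|M|\lesssim1$, we get $|s|\lesssim K^{2j}$ and $|\xi|\lesssim K^j$. When $10$ divides $j$, \eqref{sizes2} gives $|\xi(t_j)|\ge G_j/2$. Hence $G_j\lesssim K^j$ for these $j$, and then for all $j$.

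The statements on amplitudes follow from $v(\xi)\cdot\xi=0$, and from \eqref{sizes} as $i\to\infty$.
\end{proof}

\subsection{Waves of arbitrary direction}

A particle away from the centre, or a wave of coarse scale, feels only finitely many releases. Let $t\le T'$ and $0\le m\le j(t)$. A background $\tilde B$ is \emph{$m$-admissible} on $[0,t]$ if
\[
|\tilde B-B|\lesssim K^{j}\ve^{(m-j)/2}\ \text{ on $I_j$ for $j<m$},\qquad |\tilde B|\lesssim K^m\ \text{ on }[t_m,t].
\]
For example, $B_{i-1}$ is $\min(i,j(t))$-admissible. The constants below also depend on those in this definition. We use the norms
\[
|y|_m=K^m|q(0)\cdot y|+K^{-m}|y| .
\]

\begin{prop}\label{Prop-lin}
Let $\tilde B=(\tilde\xi,\tilde M)$ be $m$-admissible on $[0,t]$. Let $t'\le t$, $m'=\min(m,j(t'))$ and $n=m-m'$. Denote by $\Phi$ the flow of $\dot z=\tilde Mz$ from $t'$ to $t$, and by $\fa(k)$ the ratio $a(t)/a(t')$ for the wave on $\tilde B$ with $k(t)=k$. Then $\|\Phi\|=\|\Phi^{-1}\|\approx K^n$, and $|\Phi y|\approx|y|_m$ if $t'=0$. Moreover, for $|k|=1$ and $l\le10$,
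\begin{equation}\label{symb}
|\nabla^l\fa(k)|\lesssim(K^2/\ve)^n\,Q^{-20},\qquad Q:=K^n/|\Phi^Tk|\gtrsim1 .
\end{equation}
\end{prop}

\begin{proof}
\step{1}{Waves on $B$} Write $k=\sigma_1q+\sigma_2\xi$ with constant $\sigma_1,\sigma_2$, and define $j_*$ by $|\sigma_1|=|\sigma_2|K^{2j_*}$. The cases $\sigma_1\sigma_2=0$ follow by taking limits. By Lemma \ref{Le-hyp}, the angle between the lines $\R q$ and $\R\xi$ is bounded below. Hence, on $I_j$,
\begin{equation}\label{kprofile}
|k|\approx|\sigma_1\sigma_2|^{1/2}K^{|j-j_*|}.
\end{equation}
The line $\R k$ makes an angle $\lesssim K^{-2|j-j_*|}$ with $\R q$ if $j\le j_*$, and with $\R\xi$ if $j\ge j_*$. The growth rate $-\xi\cdot v(k)$ is Lipschitz in the angle, with a constant whose integral over $I_j$ is bounded. Summing over $j$,
\begin{equation}\label{aprofile}
a/a(0)\approx(K^2/\ve)^{\min(j,\max(j_*,0))}\quad\text{on }I_j .
\end{equation}
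In particular, the propagator of $\dot k=-M^Tk$ between $I_{j'}$ and $I_j$ has norm $\approx K^{|j-j'|}$.

\step{2}{Waves on $\tilde B$} Let $Y$ and $\tilde Y=JY$ be the fundamental matrices of the equations for $k$ on $B$ and on $\tilde B$. For times in $I_j$ with $j<m$, Duhamel's formula gives
\[
\|J-I\|\lesssim\sum_{j'\le j}K^{2(j-j')}\int_{I_{j'}}|\tilde M-M|\,\|J\| ,
\]
the last integral being stopped at the current time. Since $K^2\ve^{1/2}<1/2$, Gronwall's lemma yields $\|J-I\|\lesssim\ve^{(m-j)/2}$. Also $\det J=1$.

Two waves with the same initial data on $B$ and on $\tilde B$ therefore have comparable $|k|$. Their growth rates differ by $\lesssim K^j\ve^{(m-j)/2}$, which is integrable. After $t_m$, the quantities $|k|$ and $a$ change by bounded factors. So \eqref{kprofile} and \eqref{aprofile} hold on $\tilde B$, with $j$ replaced by $\min(j,m)$. The bounds on $\Phi$ follow because $k\cdot z$ is conserved.

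\step{3}{The symbol} Let $\bar\jmath$ be the point of $[m',m]$ nearest to $j_*$. By Step 2,
\[
Q\approx K^{2(m-\bar\jmath)},\qquad \fa(k)\approx(K^2/\ve)^{\bar\jmath-m'}\lesssim(K^2/\ve)^nQ^{-30}.
\]
Let $\vartheta$ be the angle of the unit vector $k=k(t)$. At a time $t''\in[t',t]$, with $m''=\min(m,j(t''))$, the derivative in $\vartheta$ of the angle of $k(t'')$ equals $|k(t'')|^{-2}$, because the propagator has determinant one. By \eqref{kprofile},
\[
|k(t'')|^{-2}\approx QK^{-2|m''-\bar\jmath|},\qquad |\partial_\vartheta^lk(t'')|\lesssim K^{m-m''}\lesssim Q\,|k(t'')| .
\]
For $l\ge1$, the $l$-th derivative in $\vartheta$ of the growth rate is thus $\lesssim|\tilde\xi|\,Q^lK^{-2|m''-\bar\jmath|}$. Integration in time gives $|\partial_\vartheta^l\log\fa|\lesssim Q^l$. As $\fa$ is homogeneous of degree zero, \eqref{symb} follows.
\end{proof}

\subsection{Test functions}

Let $\Delta_r=\Psi(rD)$, for $r\in2^{\Z}$, be a Littlewood--Paley partition of unity, with $\Psi\ge0$ radial and supported in $\{1/2\le|k|\le2\}$. Let $S_r=\sum_{r'\ge r}\Delta_{r'}$. Sums over scales are always dyadic.

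Let $\mathcal T$ be the set of real functions $\varphi$ such that $\hat\varphi$ is supported in $\{1/4\le|k|\le4\}$ and $\|\hat\varphi\|_{C^{10}}\le1$. These functions annihilate affine functions, and $|\varphi|+|\nabla\varphi|\lesssim(1+|z|)^{-10}$. For $r>0$ put $\varphi_r=r^{-2}\varphi(\cdot/r)$ and
\[
[\rho]_r(x)=r^{-1}\sup_{\varphi\in\mathcal T}|\langle\rho(x+\cdot),\varphi_r\rangle| .
\]
With $f=(\rho,v(D)\rho)$, we have $|\nabla^l\Delta_rf(x')|\lesssim r^{1-l}[\rho]_r(x)$ for $l\le2$ and $|x'-x|\le r$.

In the setting of Proposition \ref{Prop-lin}, the solution of the adjoint of \eqref{lin} on $\tilde B$ that equals $\varphi_r$ at time $t$ is
\[
\varphi(t')=\big(\fa(D)\varphi_r\big)\circ\Phi .
\]

\begin{cor}\label{Cor-test}
Let $\varphi\in\mathcal T$.
\begin{enumerate}
\item[(i)] If $|N(z)|\le r^2(1+|z|/r)^6$, then $|\langle N,\nabla\varphi(t')\rangle|\lesssim rK^{9n}\ve^{-n}$.
\item[(ii)] If $|h(y)|\le|y|_m$, then $|\langle h,\varphi(0)\rangle|\lesssim r(K^2/\ve)^m$.
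\item[(iii)] If $h$ is bounded and $\|\Delta_{r'}h\|_{L^\infty}\le r'E(r')$, where $\log E$ is a $1$-Lipschitz function of $\log r'$, then $|\langle h,\varphi(0)\rangle|\lesssim r(K/\ve)^mE(rK^{-m})$.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{symb}, $\fa(D)\varphi$ is $O((K^2/\ve)^n)$ times an element of $\mathcal T$. The change of variables $\Phi$ then gives (i) and (ii).

For (iii), insert a cutoff $\tilde\Psi(r'\Phi^Tk)$, where $\tilde\Psi$ is supported in an annulus and equals $1$ on the support of $\Psi$. On the support of the resulting symbol, $Q\approx K^mr'/r$, and each derivative of the cutoff with respect to $rk$ costs a factor $Q$. The block $\Delta_{r'}h$ is therefore paired with a function of $L^1$ norm $\lesssim(K^2/\ve)^mQ^{-10}$. Since $r'E(r')\lesssim Q^2\,rK^{-m}E(rK^{-m})$, the sum over dyadic $Q\gtrsim1$ converges.
\end{proof}

\section{Reformulation of the nonlinear problem}\label{S5}

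\subsection{The initial datum}

Let $\Lambda$ be large. Define $\alpha,\beta$ and three sequences of lengths by
\[
(\Lambda K)^\alpha=1/\ve,\qquad \Lambda^\beta=K,\qquad r_i=\Lambda^{-i},\qquad \mu_i=K^{-i}r_i,\qquad \ell_i=\Lambda^{1/8}r_i .
\]
Every sufficiently small $\alpha$ is obtained in this way, and $\beta<\alpha$. Fix $\zeta\in C_c^\infty(\R)$ with $0\le\zeta\le1=\zeta(0)$. With the initial values \eqref{init}, set
\begin{equation}\label{datum}
\begin{gathered}
\rho_*=\sum_{i\ge0}\theta_i,\qquad \theta_i(y)=\mu_i\,a_i(0)\,\zeta_i(y)\sin\frac{k_i(0)\cdot y}{\mu_i},\\
\zeta_i(y)=\zeta\Big(\frac{K^iq(0)\cdot y}{\ell_i}\Big)\,\zeta\Big(\frac{K^{-i}q(0)^\perp\cdot y}{\ell_i}\Big).
\end{gathered}
\end{equation}
The cutoff $\zeta_i$ is supported where $|y|_i\lesssim\ell_i$, and $|\zeta_i(y)-\zeta_i(y')|\lesssim|y-y'|_i/\ell_i$. These supports shrink to the origin. Moreover $\|\nabla^l\theta_i\|_{L^\infty}\lesssim\ve^i\mu_i^{1-l}$ for $l\le2$, and $\ve^i=\mu_i^\alpha$. So $\rho_*$ is a compactly supported $C^{1,\alpha}$ function, smooth away from the origin.

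We consider data $\rho_0=\rho_*+h\in C^{1,\alpha}\cap L^2$ such that
\begin{equation}\label{hsmall}
\|h\|_*:=\sup_{r\in2^\Z}\frac{\|\Delta_rh\|_{L^\infty}}{\min(r^{1+\alpha},r^{1-\alpha})}\le\Lambda^{-1}.
\end{equation}
This follows from \eqref{ball} if $\delta$ is small. Then $\|\Delta_r\rho_0\|_{L^\infty}\lesssim rE(r)$, with
\begin{equation}\label{Eenv}
E(r)=\sum_{l\ge0}\ve^l\min\Big(\frac r{\mu_l},\frac{\mu_l}r\Big)+\Lambda^{-1}\min(r,1/r)^\alpha .
\end{equation}

\subsection{The bootstrap assumptions}

Let $f=(\rho,u)$ be the solution on $[0,T)$, and let $X(t,y)$ be its flow. To each scale $r$ we attach the integer $\nu(r)$ such that $\Lambda^{-1/2}<r/r_{\nu(r)}\le\Lambda^{1/2}$, and the number
\[
\omega(r)=\min\big(r/r_{\nu(r)},\,r_{\nu(r)}/r\big)^{1/4}.
\]
Note that $\sum_{\nu(r)=i}\omega(r)\lesssim1$ uniformly in $\Lambda$. The backgrounds of the solution are
\[
B_i(t)=\sum_{\nu(r)\le i}\nabla\Delta_rf(t,X(t,0)),\qquad i\ge-1 .
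\]
Together with \eqref{init}, they determine the waves $(k_i,a_i)$, the times $t_j$ and the numbers $G_j$ of Section \ref{S3}. Their limit $B=\nabla f(t,X(t,0))$ satisfies \eqref{transp}. On compact subintervals of $[0,T)$ we have $B_i\to B$ uniformly, hence $s_i\to1$ uniformly. So $j(t)<\infty$ for all $t<T$.

For a point $x$ at distance $d=|x-X(t,0)|$ from the central particle, we set
\[
m(t,r,x)=\min\big\{j(t),\ \nu(\max(r,d))_+\big\},\qquad \Gamma(t,r,x)=G_m\,\he^{\,|\nu(r)-m|} .
\]
The index $m$ counts the releases felt at scale $r$ near $x$ up to time $t$. It satisfies $m\le\nu(r)_+$. We assume on an interval $[0,T']\subset[0,T)$ that
\begin{gather}
[\rho(t)]_r(x)\le A\,\Gamma(t,r,x)\,\omega(r)\quad\text{for all $r>0$ and $x\in\R^2$},\label{B1}\\
\text{the backgrounds $B_i$ form a cascade with error $\eta$.}\label{B2}
\end{gather}

By Lemma \ref{Le-hyp}, we may replace $G_m$ by $K^m$ in estimates. Until the end of Section \ref{S6}, implicit constants may depend on $L$ and $A$, but never on $\Lambda$, $T'$, $h$ or the indices. We take $\Lambda$ large in terms of $L$ and $A$, and $o(1)$ refers to the limit $\Lambda\to\infty$, with the same uniformity. The letter $c$ in an exponent denotes an absolute constant.

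\subsection{First consequences}

Changing $m$ or $\nu(r)$ by one unit changes $\Gamma$ by a bounded factor, whereas it corresponds to a factor $\Lambda$ in scale or in distance. Hence the weight varies slowly:
\begin{equation}\label{temp}
\Gamma(t,r',x')\,\omega(r')\lesssim\Gamma(t,r,x)\,\omega(r)\,\max\Big(\frac r{r'},\frac{r'}r\Big)^{1/2}\Big(1+\frac{|x'-x|}r\Big)^{1/4}.
\end{equation}
We bound the blocks of scale less than $r$ by their size, and the others by Taylor's formula. With \eqref{B1} and \eqref{temp}, this gives
\begin{equation}\label{Taylor}
|f(x+z)-f(x)-\nabla S_rf(x)z|\lesssim r\,\Gamma(t,r,x)\,\omega(r)\,(1+|z|/r)^{9/4}.
\end{equation}

The next lemma allows us to use Section \ref{S4} along every particle.

\begin{lem}\label{Le-adm}
Let $t\le T'$ and $y\in\R^2$.
\begin{enumerate}
\item[(i)] Let $r>0$ and $m=m(t,r,X(t,y))$. The background $t'\mapsto\nabla S_rf(t',X(t',y))$ is $m$-admissible on $[0,t]$. With $m'=\min(m,j(t'))$, we have
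\[
\Gamma(t',r,X(t',y))\lesssim K^{m'}\he^{\,|\nu(r)-m'|}.
\]
\item[(ii)] Let $z(t')=X(t',y')-X(t',y)$ with $y'\ne y$, and let $m=m(t,|z(t)|,X(t,y))$. Then $|z(t)|\approx|y'-y|_m$, and $|z(t')|\lesssim K^{m-m'}|z(t)|$ with $m'$ as in \emph{(i)}.
\item[(iii)] Let $\zeta_i(y)\ne0$ and $m=\min(i,j(t))$. Then $|X(t,y)-X(t,0)|\lesssim K^{i-m}\ell_i$. Consequently $m(t,r,x)=m$ whenever $\nu(r)=i$ and $|x-X(t,y)|\le\Lambda^{1/4}r_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Summing \eqref{B1} over scales gives
\begin{equation}\label{F1}
|\nabla S_rf(t,x)|+\Gamma(t,r,x)\lesssim K^{m(t,r,x)} .
\end{equation}
Let $R=\max(r,d)$. If $\nu(R)\ge j=j(t)$, we also have
\begin{equation}\label{F2}
|\nabla S_rf(t,x)-B(t)|+\Gamma(t,r,x)\lesssim K^j\he^{\,\nu(R)-j}.
\end{equation}
Indeed, the blocks of scale less than $R$ are summed at $x$ and at $X(t,0)$ separately. The remaining blocks are compared at these two points by the mean value theorem and \eqref{temp}.

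Let $r(t')=r$ in case (i) and $r(t')=|z(t')|$ in case (ii). Let $R(t')$ be the larger of $r(t')$ and $|X(t',y)-X(t',0)|$. By \eqref{Taylor} and \eqref{F1},
\[
\Big|\frac{d}{dt'}\log R\Big|\lesssim K^{\min(j(t'),\,\nu(R)_+)} .
\]
We have $t-t_m\lesssim K^{-m}$, and $\Lambda$ is large. A continuity argument shows that, on $[t_m,t]$, the exponent stays at most $m+1$ and $R(t')\approx R(t)$.

On each earlier interval $I_j$, the quantity $R$ changes by a bounded factor. Hence $\nu(R)\ge m-1-(m-j)/10$ on $I_j$. We apply \eqref{F2} when $j\le m-2$ and \eqref{F1} otherwise, and (i) follows.

In case (ii), \eqref{Taylor} allows us to write $\dot z=\tilde Mz$, where $\tilde M$ is trace-free and differs from $\nabla S_{|z|}u(t',X(t',y))$ by $O(\Gamma)$. The same estimates show that $(\nabla S_{|z|}\rho,\tilde M)$ is $m$-admissible, and Proposition \ref{Prop-lin} gives (ii).

For (iii), let $d=|X(t,y)-X(t,0)|$ and $m_1=\min(j(t),\nu(d)_+)$. By (ii) for the particles $0$ and $y$,
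\[
d\lesssim|y|_{m_1}\lesssim K^{|i-m_1|}\ell_i .
\]
If $m_1<m$, then $d>\Lambda^{-m_1-1/2}$, which contradicts this bound for large $\Lambda$. If $m\le m_1\le i$, then $m_1=m$ and we are done. If $m_1>i$, then $d\le r_i$. The last assertion follows because $x$ is then within distance $\Lambda^{1/2-m}$ of $X(t,0)$.
\end{proof}

\section{Nonlinear stability}\label{S6}

\subsection{A Duhamel formula along particles}

Fix a particle $y$ and any background $\tilde B=(\tilde\xi,\tilde M)$. Define the remainders by
\[
(\theta,w)(t,z)=f(t,X(t,y)+z)-f(t,X(t,y))-\tilde B(t)z .
\]
Then $\operatorname{div}w=0$, and the function $\tilde\rho=\rho(t,X(t,y)+\cdot)$ satisfies
\[
\partial_t\tilde\rho+\tilde Mz\cdot\nabla\tilde\rho+\tilde\xi\cdot v(D)\tilde\rho=-\operatorname{div}(\theta w)+\text{an affine function of $z$}.
\]
Since $\varphi(t')$ annihilates affine functions, we obtain the exact identity
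\begin{equation}\label{Duh}
\langle\rho(t,X(t,y)+\cdot),\varphi_r\rangle=\langle\rho_0(y+\cdot),\varphi(0)\rangle+\int_0^t\langle\theta w,\nabla\varphi(t')\rangle\,dt' .
\end{equation}

Let $i=\nu(r)$, $m=m(t,r,X(t,y))$ and $\Gamma=\Gamma(t,r,X(t,y))$, and suppose that $\tilde B$ is $m$-admissible. We record two estimates for the terms of \eqref{Duh}.

The first concerns the datum. By Corollary \ref{Cor-test}(iii) and \eqref{Eenv}, the packet $\theta_l$ contributes at most a constant times
\[
r\,K^m\ve^{\,l-m}K^{|l-m|}\min(r/r_l,\,r_l/r).
\]
For $l=i$ this is $\lesssim r\Gamma\omega(r)^4$. For $l\neq i$ the minimum is at most $\Lambda^{1/2-|l-i|}$, and the sum over these $l$ is $\lesssim r\Gamma\Lambda^{-1/2}$. By the definition of $\alpha$, the perturbation $h$ contributes at most a constant times
\[
r\,\Lambda^{-1}K^m(\ve K^\alpha)^{|i-m|}\lesssim r\Gamma\Lambda^{-1}.
\]
This is the point where the sharp growth rate in \eqref{symb} is needed. With the convention $\theta_i=0$ and $\zeta_i=0$ for $i<0$, we conclude that
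\begin{equation}\label{initial}
|\langle\rho_0(y+\cdot),\varphi(0)\rangle|\lesssim r\Gamma\omega(r)^4,\qquad
|\langle(\rho_0-\theta_i)(y+\cdot),\varphi(0)\rangle|\lesssim r\Gamma\Lambda^{-1/2}.
\end{equation}

The second estimate concerns the time integral. For $t'\le t$, put
\[
m'=\min(m,j(t')),\qquad n'=|i-m'|,\qquad \Gamma'=K^{m'}\he^{\,n'} .
\]
Then $m-m'\le n'$ and $\Gamma'\lesssim\Gamma\,\he^{\,m-m'}$. Therefore
\begin{equation}\label{kernel}
\Gamma'^2\,\ve^{-(m-m')}K^{cn'}\lesssim\Gamma\,K^{m'}\ve^{\,n'/4}\le\Gamma\,\mathsf w_i(t'),
\end{equation}
where $\mathsf w_i(t')=K^{\bar m}\ve^{|i-\bar m|/4}$ with $\bar m=\min(i_+,j(t'))$. This weight does not depend on the particle, and $\int_0^{T'}\mathsf w_i\lesssim1$ uniformly in $i$.

\subsection{Between the packets}

\begin{lem}\label{Le-gap}
On $[0,T']$ we have $[\rho(t)]_r(x)\lesssim\Gamma(t,r,x)\,\omega(r)^2$.
\end{lem}

\begin{proof}
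Write $x=X(t,y)$ and use \eqref{Duh} with the background of Lemma \ref{Le-adm}(i). By \eqref{Taylor}, at time $t'$,
\[
|\theta w|\lesssim\Gamma'^2\omega(r)^2\,r^2(1+|z|/r)^{6}.
\]
Corollary \ref{Cor-test}(i) and \eqref{kernel} bound the integral in \eqref{Duh} by a constant times $r\Gamma\omega(r)^2$. The initial term is bounded by \eqref{initial}.
\end{proof}

\subsection{At the scale of a packet}

Lemma \ref{Le-gap} improves \eqref{B1} only when $\omega(r)$ is small. At the other scales we compare the solution with a plane wave. Fix $i\in\Z$, and attach to each particle $y$ the functions
\[
\Theta^y(t,z)=\mu_i\,a_i(t)\,\zeta_i(y)\sin\frac{k_i(0)\cdot y+k_i(t)\cdot z}{\mu_i},\qquad V^y=\big(\Theta^y,\ v(k_i)\Theta^y\big).
\]
They are zero if $i<0$. The function $\Theta^y$ solves \eqref{lin} on $B_{i-1}$.

When $\nu(r)=i$, the index $m(t,r,X(t,y))$ and the weight $\Gamma(t,r,X(t,y))$ do not depend on $r$. We call them $m$ and $b=b(t,y)$, and put $n=|i-m|$. If $\zeta_i(y)\neq0$, then $m=\min(i,j(t))$ by Lemma \ref{Le-adm}(iii). By \eqref{sizes}, the wave then has wavelength $\approx K^{-n}r_i$ and slope $|g_i|\approx\ve^{n/4}b$. Hence
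\begin{equation}\label{C1}
[\Theta^y(t)]_r(0)\le C_1\,b\,\omega(r)\qquad\text{for }\nu(r)=i,
\end{equation}
where $C_1$ depends only on $L$. We measure the discrepancy by
\[
\cE_i(t)=\sup_{t'\le t}\ \sup_{y}\ \sup_{\nu(r)=i}\ \frac{\big[\rho(t',X(t',y)+\cdot)-\Theta^y(t')\big]_r(0)}{b(t',y)} .
\]

\begin{lem}\label{Le-wave}
We have $\sup_i\cE_i(T')=o(1)$.
\end{lem}

\begin{proof}
Write $\cE=\cE_i$ and $\cL=\cE\log(e+1/\cE)$. Both functions are nondecreasing and $\lesssim1$. By \eqref{B1} and \eqref{C1}, the quotient in the definition of $\cE$ is $\lesssim\min(\cE,\omega(r))$, and
\begin{equation}\label{logsum}
\sum_{\nu(r)=i}\min(\cE,\omega(r))\lesssim\cL .
\end{equation}

\step{1}{Choice of the background} If $\zeta_i(y)=0$, we take $\tilde B=\sum_{\nu(r)<i}\nabla\Delta_rf(t,X(t,y))$. It is $m$-admissible by Lemma \ref{Le-adm}(i), since an $(m-1)$-admissible background is also $m$-admissible.

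If $\zeta_i(y)\ne0$, we take $\tilde B=B_{i-1}$, which is $m$-admissible too. By Lemma \ref{Le-adm}(iii), \eqref{temp} and the mean value theorem, it differs from the previous expression by
\[
\lesssim K^n\ell_i\,\frac{b}{\Lambda^{1/2}r_i}=o(1)K^nb .
\]
In both cases $\Theta^y$ solves \eqref{lin} on $\tilde B$. We claim that the corresponding remainders satisfy
\begin{equation}\label{claim}
|(\theta,w)(z)-V^y(z)+V^y(0)|\lesssim b\,\Big(|z|\,\cL+o(1)K^{cn}\,r_i\,(1+|z|/r_i)^3\Big).
\end{equation}

\step{2}{Decomposition by scales} For $|z|\ge\Lambda^{1/4}r_i$, the claim follows from \eqref{Taylor} at scale $r_i$, because the exponent there is less than $3$. Let $|z|\le\Lambda^{1/4}r_i$, and define $y'$ by $X(t,y')=X(t,y)+z$. Then $b(t,y')\approx b$.

By Taylor's formula and \eqref{temp}, the blocks of $f$ with $\nu(r)<i$ contribute $\lesssim b|z|^2/(\Lambda^{1/2}r_i)$. Those with $\nu(r)>i$ contribute $\lesssim b\Lambda^{-1/2}r_i$. If $V^y$ has a nonzero block with $\nu(r)\neq i$, then its wavelength is $\lesssim\Lambda^{-1/2}r_i$, and its size is $\lesssim b\Lambda^{-1/2}r_i$. All these terms are allowed in \eqref{claim}.

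It remains to treat $\nu(r)=i$. Let $D^y=f(t,X(t,y)+\cdot)-V^y$. If $r\ge|z|$, then
\[
|\Delta_rD^y(z)-\Delta_rD^y(0)|\lesssim b\,|z|\min(\cE,\omega(r)).
\]
If $r<|z|$, then $\Delta_rD^y(0)$ and $\Delta_rD^{y'}(0)$ obey the same bound, and
\[
\Delta_rD^y(z)=\Delta_rD^{y'}(0)+\Psi(rk_i/\mu_i)\,\big(V^{y'}(0)-V^y(z)\big).
\]
By \eqref{logsum}, this proves \eqref{claim} up to the single additional term $|V^{y'}(0)-V^y(z)|$, which occurs only if $\nu(|z|)=i$.

The velocity component of every $V^y$ is orthogonal to $k_i$. So the additional term is absent from $k_i\cdot w$, and we have already proved, for all $z$ and all times, that
\begin{equation}\label{normal}
\frac{|k_i\cdot w(z)|}{|k_i|}\lesssim b\,\Big(|z|\,\cL+o(1)K^{cn}\,r_i\,(1+|z|/r_i)^3\Big).
\end{equation}

\step{3}{The phase mismatch} We may assume that $\zeta_i(y)$ or $\zeta_i(y')$ is nonzero. Then $m=\min(i,j(t))$ by Lemma \ref{Le-adm}(iii). The additional term is bounded by a constant times
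\[
\mu_i|a_i(t)|\,|\zeta_i(y')-\zeta_i(y)|+\zeta_i(y)\,|a_i(t)|\,\big|k_i(t)\cdot z-k_i(0)\cdot(y'-y)\big| .
\]
We have $\mu_i|a_i|\lesssim b\,r_i$, and $|y'-y|_i\lesssim K^n|z|$ by Lemma \ref{Le-adm}(ii). So the first summand is $\lesssim\Lambda^{-1/8}K^nb|z|$.

In the second summand $\tilde B=B_{i-1}$. Thus $z(t')=X(t',y')-X(t',y)$ satisfies
\[
\frac{d}{dt'}\big(k_i\cdot z\big)=k_i\cdot w(t',z(t')).
\]
We integrate this identity and apply \eqref{normal} at time $t'$. The factors that appear satisfy
\[
|a_i(t)||k_i(t')|\lesssim b\,K^{n'},\qquad |z(t')|\lesssim K^{n'}|z|,\qquad \int_0^t\Gamma'K^{cn'}\,dt'\lesssim1 .
\]
As $\cL$ is nondecreasing, the result is bounded by the right-hand side of \eqref{claim}. The claim is proved.

\step{4}{Osgood's lemma} Fix a large number $R$, and let $r_i/R\le r\le Rr_i$. In this step $o(1)$ may depend on $R$. Write $(\bar\theta,\bar w)=V^y-V^y(0)$. Then $\operatorname{div}(\bar\theta\bar w)=0$, and $\langle\Theta^y(t'),\varphi(t')\rangle$ is constant in $t'$. So \eqref{Duh} becomes
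\begin{multline*}
\langle\rho(t,X(t,y)+\cdot)-\Theta^y(t),\varphi_r\rangle\\
=\langle\rho_0(y+\cdot)-\Theta^y(0),\varphi(0)\rangle+\int_0^t\langle\theta w-\bar\theta\bar w,\nabla\varphi(t')\rangle\,dt' .
\end{multline*}

For the initial term, note that
\[
|\theta_i(y+y')-\Theta^y(0,y')|\lesssim\mu_i\ve^iK^n|y'|_m/\ell_i .
\]
By Corollary \ref{Cor-test}(ii), this difference contributes $\lesssim r\Lambda^{-1/8}K^m\ve^n$. With \eqref{initial}, the initial term is $o(1)\,rb$.

For the integral, \eqref{claim} and $|(\bar\theta,\bar w)|\lesssim\Gamma'|z|$ give, at time $t'$,
\[
|\theta w-\bar\theta\bar w|\lesssim\Gamma'^2K^{cn'}\big(\cL(t')+o(1)\big)\,r^2(1+|z|/r)^6 ,
\]
with a constant independent of $R$. We apply Corollary \ref{Cor-test}(i) and \eqref{kernel}. At the scales $r$ not considered here, the discrepancy is $\lesssim R^{-1/4}$. Altogether,
\[
\cE(t)\le CR^{-1/4}+o(1)+C\int_0^t\mathsf w_i\,\cE\log(e+1/\cE)\,dt' ,
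\]
where $C$ is independent of $i$, $R$ and $\Lambda$. Since $\int\mathsf w_i\lesssim1$, Osgood's lemma shows that $\cE(T')$ is as small as we wish, uniformly in $i$, if first $R$ and then $\Lambda$ are large enough.
\end{proof}

\subsection{Bootstrap argument}

\begin{prop}\label{Prop-boot}
There is $A$, depending only on $L$, such that for all large $\Lambda$ and all data satisfying \eqref{hsmall}, the bounds \eqref{B1} and \eqref{B2} hold on $[0,T)$.
\end{prop}

\begin{proof}
\step{1}{Improvement} Choose $A\ge2(C_1+1)$, with $C_1$ as in \eqref{C1}, and assume \eqref{B1} and \eqref{B2} on $[0,T']$. By Lemma \ref{Le-gap}, there is $\omega_0>0$, independent of $\Lambda$, such that \eqref{B1} holds with $A/2$ whenever $\omega(r)\le\omega_0$. For large $\Lambda$, Lemma \ref{Le-wave} gives $\cE_i\le\omega_0$. At the remaining scales we then have $[\rho]_r\le(C_1+1)\Gamma\omega(r)$. So \eqref{B1} holds everywhere with $A/2$.

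At the central particle, $b=b_i$ and $\nabla V^0(0)=W_i$. By \eqref{logsum} and Lemma \ref{Le-wave},
\[
B_i-B_{i-1}=\sum_{\nu(r)=i}\nabla\Delta_rV^0(0)+o(1)\,b_i .
\]
The sum equals $W_i$ unless $K^n\gtrsim\Lambda^{1/2}$. In that case both the sum and $W_i$ are $\lesssim\ve^{n/4}b_i=o(1)b_i$. The same estimate for negative $i$ gives $|B_{-1}|\le o(1)\sum_{i<0}\he^{|i|}$. Hence \eqref{B2} holds with $\eta/2$.

\step{2}{Continuity} At $t=0$ we have $\Phi=I$ and $\fa=1$, and the preceding estimates involve only the datum. In particular \eqref{initial} holds with a constant depending only on $L$, and $\cE_i(0)=o(1)$. After increasing $A$ in terms of $L$, the improved bounds hold at $t=0$.

Suppose that \eqref{B1} and \eqref{B2} hold on $[0,T')$ with $T'<T$. By Proposition \ref{Prop-cascade}, the weights can only jump upwards at $T'$. So the bounds hold on $[0,T']$, and they improve there by Step 1.

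On a slightly longer interval, $j(t)$ is constant after $T'$, and $f$ is bounded in $C^{1,\alpha}$. On that interval, with a constant $C'$ depending on the solution,
\[
[\rho]_r\le C'\min(r^\alpha,r^{-1}),\qquad |B_i-B_{i-1}|+|W_i|\le C'(\ve K)^i .
\]
As $\ve K<\he$, these inequalities imply \eqref{B1} for $|\nu(r)|$ large and \eqref{casc} for $i$ large. The remaining scales and indices range over a compact set, and are handled by the continuity of $f$ in $C^1$. Thus both bounds persist beyond $T'$.
\end{proof}

\section{Proof of the main theorems}\label{S7}

\begin{proof}[Proof of Theorem \ref{Th-main}]
Let $\rho_*$ be given by \eqref{datum}, and choose $\delta$ so that \eqref{ball} implies \eqref{hsmall}. Put $x(t)=X(t,0)$. By Proposition \ref{Prop-boot}, the results of Sections \ref{S3} and \ref{S4} apply on every compact subinterval of $[0,T)$.

Each $t<T$ belongs to some $I_j$, and $|I_j|\lesssim K^{-j}$. Hence $T\lesssim1$. Letting $r\to0$ in \eqref{F1}, we find
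\begin{equation}\label{final}
|\nabla f(t,x)|\lesssim K^{\min(j(t),\ \nu(|x-x(t)|)_+)} .
\end{equation}
If $j(t)$ were bounded, \eqref{final} would contradict the continuation criterion. So $t_j\uparrow T$, and \eqref{sizes} gives $T-t\approx K^{-j(t)}$. We also have $K^{\nu(d)_+}\approx\max(1,d^{-\beta})$. Statement (i) now follows from \eqref{final} and from the estimate $|\xi|\approx K^{j(t)}$ in Lemma \ref{Le-hyp}.

By \eqref{B1}, $\|\Delta_rf\|_{L^\infty}\lesssim r^{1-\beta}$ for $r\le1$. Together with the $L^2$ bound, this shows that $\rho$ and $u$ are bounded in $C^{1-\beta}$ up to time $T$. As $\rho$ is transported by a bounded velocity, $x(t)$ converges to a point $x_T$, and $\rho(t)$ converges uniformly to some $\rho_T\in C^{1-\beta}$.

On compact sets not containing $x_T$, the index $m$ stays bounded as $t\to T$. There, \eqref{B1} gives $[\rho_T]_r\le C'\he^{\,\nu(r)}$ for $r\le1$, so $\rho_T$ is $C^1$.

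Finally, for $t\ge t_i$ the wave $\Theta^0$ has slope $\approx K^i$ and wavelength $\approx r_i$, with constants depending only on $L$. By Lemma \ref{Le-wave}, $[\rho(t)]_r(x(t))\gtrsim K^i$ for some $r\approx r_i$. Letting $t\to T$, we obtain $[\rho_T]_r(x_T)\gtrsim r^{-\beta}$ along a sequence of scales tending to zero. This excludes $C^\sigma$ regularity near $x_T$ for $\sigma>1-\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-dense}]
The preceding proof uses \eqref{ball} only through \eqref{hsmall}. Let $x_0$ be the centre of the given ball. For $\mu\in2^{-\mathbb N}$ and a constant $N>0$, consider
\[
\rho_0^\mu=\bar\rho+N\mu^{1-\alpha}\rho_*\Big(\frac{\cdot-x_0}{\mu}\Big).
\]
If $\rho$ solves \eqref{IPM}, so does $a\rho(a\mu t,x_0+\mu x)$ for every $a>0$. With $a=N^{-1}\mu^{\alpha-1}$, the datum $\rho_0^\mu$ is transformed into $\rho_*+h$, where $h=a\bar\rho(x_0+\mu\,\cdot)$. We have
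\[
\|\Delta_rh\|_{L^\infty}\le a\,\|\bar\rho\|_*\min\big((\mu r)^{1+\alpha},(\mu r)^{1-\alpha}\big),
\]
so $\|h\|_*\le\|\bar\rho\|_*/N$. Fix $N>2\Lambda\|\bar\rho\|_*$. Then \eqref{hsmall} holds after rescaling for all data in a $C^{1,\alpha}\cap L^2$ neighbourhood of $\rho_0^\mu$. Hence $\rho^\mu_0\in\mathcal S$, and its lifespan is $\lesssim\mu^\alpha/N$.

As $\mu\to0$, the difference $\rho_0^\mu-\bar\rho$ is eventually supported in the given ball. It has size $O(\mu^{1-\alpha})$ in $H^1$ and $O(\mu^{1-\alpha-\sigma})$ in $C^\sigma$.
\end{proof}

\end{document}
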